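\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\bA{\mathbb{A}}
\def\bM{\mathbb{M}}
\def\bP{\mathbb{P}}
\def\bT{\mathbb{T}}
\def\bW{\mathbb{W}}
\def\dG{d\Gamma}
\def\ta{\tilde a}
\def\Keff{K_{\mathrm{eff}}}
\def\Kout{K_{\mathrm{out}}}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}
\def\one{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}

\title{Landau quasi-particles in the dilute Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-particle excitations of a dilute gas of spin $1/2$ fermions in three dimensions, at zero temperature and in the thermodynamic limit. The interaction is a smooth repulsive potential of finite range and arbitrary strength, with scattering length $a$. We prove that a particle added to an exact ground state, outside the Fermi ball, propagates as a damped quasi-particle: on average over the momentum, its spectral function is asymptotically a Lorentzian. We determine the centre and the width at second order in $k_Fa$. They agree with the prediction made by Galitskii in 1958, which contains the effective mass of the dilute gas and Landau's quadratic law for the damping. The proof combines a dispersion relation in the momentum with a reduction of the dilute gas to a weak, bounded and local interaction.
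\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the excitations of a three-dimensional gas of spin $1/2$ fermions with a repulsive, short-ranged interaction. Let $\rho$ be the density, $k_F=(3\pi^2\rho)^{1/3}$ the Fermi momentum and $a$ the scattering length. The gas is dilute if $k_Fa\ll1$. According to Landau \cite{La}, a particle added to the ground state should behave as a free particle with a modified mass, and with a lifetime that diverges at the Fermi surface. In 1958 Galitskii \cite{Ga} computed its complex energy by a formal summation of diagrams. In units $\hbar=2m=1$, for $|k|>k_F$, he found
\begin{equation}\label{eq:Gal}
E(k)=|k|^2+4\pi a\rho+a^2k_F^4\,\Sigma(|k|/k_F)
\end{equation}
up to higher orders, where $\Sigma$ is a universal function, recalled in (\ref{eq:Sigma}). Near the Fermi surface, the real and imaginary parts of (\ref{eq:Gal}) give
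\begin{equation}\label{eq:mass}
\frac{m^*}{m}\simeq1+\frac{8}{15\pi^2}(7\log2-1)(k_Fa)^2\;,\qquad -\im E(k)\simeq\frac2\pi(k_Fa)^2(|k|-k_F)^2\;.
\end{equation}
Together with the Huang-Yang formula for the ground state energy \cite{HY}, these are the classical predictions for the dilute Fermi gas; see \cite[Section 11]{FW}.

The ground state energy is by now well understood. Its first correction was established by Lieb, Seiringer and Solovej \cite{LSS}. Falconi, Giacomelli, Hainzl and Porta \cite{FGHP} gave a second proof, by bosonization, and pointed to two further goals: the Huang-Yang formula and the excitation spectrum. The first was reached by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2}. Beyond the energy, Benedikter, Giacomelli, Lauritsen and Lill \cite{BGLL} computed the averaged momentum distribution of a trial state. To our knowledge, Eq.~(\ref{eq:Gal}) has remained open.

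The difficulty is that (\ref{eq:Gal}) describes a resonance, whose energy is of order one in a system with extensive ground state energy. It cannot be read off from bounds on the energy density. One has to follow the dynamics, around a ground state that is not explicitly known, for times as long as the lifetime. The renormalization group constructions of Fermi liquids \cite{DR,FKT,BGM} concern weak interactions in two dimensions, in imaginary time. The closest result in real time is due to Lukkarinen and Spohn \cite{LS}. They proved exponential damping of the equilibrium field correlation for the weakly nonlinear lattice Schr\"odinger equation, for short kinetic times and on average over the momentum.

Here we prove (\ref{eq:Gal}), for exact ground states, in the thermodynamic limit and for all kinetic times. As in \cite{LS}, the momentum is averaged. The starting point is that, at zero temperature, a quasi-particle is {\it faster than all its decay products}. This makes the Green function analytic in the momentum, and at complex momentum second order perturbation theory is enough. Analyticity of this kind underlies the forward dispersion relations of potential scattering \cite{Kh}, and its connection with the Cauchy law is discussed in \cite{AW}.

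To compare velocities we need a Lieb-Robinson bound \cite{LR,NSY}. For continuum fermions such bounds are available with an ultraviolet regularization \cite{GNRS,HLS}, and in one dimension \cite{LLS}. We need one with a nearly optimal velocity, for a potential that is very singular on the scale $1/k_F$. We obtain it by showing that, at bounded excitation energy, the dilute gas is equivalent to all orders to a system with a weak and bounded local interaction. This step uses the functional calculus of Cheeger, Gromov and Taylor \cite{CGT}. We also use operators with restricted energy transfer, in the spirit of \cite{Bu,Ha}.

The result is stated in Section \ref{sec:res}. Section \ref{sec:pre} contains a heuristic discussion and a priori estimates. In Section \ref{sec:loc} we construct the effective local Hamiltonian, and in Section \ref{sec:pert} we expand the Green function for short times. In Section \ref{sec:mem} we derive a closed equation for the added particle, which we solve in Section \ref{sec:proof}. The appendices deal with the scattering equation, with the Lieb-Robinson bound, and with the function $\Sigma$.

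\section{Main result}\label{sec:res}

Let $\Lambda_L$ be the three-dimensional torus of side $L$, and $\mathcal F$ the fermionic Fock space over $L^2(\Lambda_L;\mathbb C^2)$. For a chemical potential $\mu>0$, and with $V$ periodized, let
\begin{equation}
\cH=\sum_\sigma\int dx\,a^*_{x,\sigma}(-\Delta-\mu)a_{x,\sigma}+\frac12\sum_{\sigma,\sigma'}\int dxdy\,V(x-y)a^*_{x,\sigma}a^*_{y,\sigma'}a_{y,\sigma'}a_{x,\sigma}\;,
\end{equation}
and $K=\cH-\inf\operatorname{spec}\cH\ge0$. Let $\Psi$ be any normalized ground state, $K\Psi=0$. We set $\rho=L^{-3}\langle\Psi,\cN\Psi\rangle$, with $\cN$ the number operator, and $k_F=(3\pi^2\rho)^{1/3}$. The dilute limit is $\mu\to0$ at fixed $V$; we shall see that $k_F^2/\mu\to1$. For $k\in\frac{2\pi}L\mathbb Z^3$, the Green function is
\begin{equation}
G_\sigma(k,t)=\langle\Psi,\hat a_{k,\sigma}\,e^{-it(K+\mu)}\,\hat a^*_{k,\sigma}\Psi\rangle\;.
\end{equation}

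To define $\Sigma$, let $n$ be the characteristic function of the unit ball. For $k,p,q\in\mathbb R^3$ put
\begin{gather*}
p_\pm=\tfrac12(k+p)\pm q\;,\qquad\Omega=p_+^2+p_-^2-p^2-k^2=2q^2-\tfrac12|k-p|^2\;,\\
N=n(p)(1-n(p_+))(1-n(p_-))+(1-n(p))n(p_+)n(p_-)\;.
\end{gather*}
For $\im\zeta>0$ we set
\begin{equation}\label{eq:Sigma}
\Sigma(|k|,\zeta)=(8\pi)^2\int\frac{dpdq}{(2\pi)^6}\Big(\frac{n(p)}{2q^2}-\frac{N}{\Omega-\zeta}\Big)\;,\qquad\Sigma(|k|)=\lim_{\eta\downarrow0}\Sigma(|k|,i\eta)\;.
\end{equation}
By Appendix \ref{app:Sigma}, the limit is locally uniform, and for $x>1$
\begin{equation}\label{eq:ImSigma}
-\im\Sigma(x)=\frac{2}{15\pi x}\Big(5x^2-7+2(2-x^2)_+^{5/2}\Big)>0\;.
\end{equation}

\begin{theorem}\label{thm:main}
Let $V\in C_c^\infty(\mathbb R^3)$ be radial and nonnegative, with scattering length $a>0$. Let $E(k)$ be given by (\ref{eq:Gal}). Then, for every continuous $w$ with compact support in $\{|p|>1\}$, every $T>0$ and $\sigma=\,\uparrow,\downarrow$:
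\begin{equation}\label{eq:main}
\lim_{\mu\to0}\ \limsup_{L\to\infty}\ \sup_\Psi\ \sup_{0\le t\le T/(a^2k_F^4)}\ \Big|\frac1{(k_FL)^3}\sum_kw(k/k_F)\Big(e^{iE(k)t}G_\sigma(k,t)-1\Big)\Big|=0\;,
\end{equation}
where $\Psi$ runs over all normalized ground states.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Equivalently, consider the spectral measure of $(K+\mu-|k|^2-4\pi a\rho)/(a^2k_F^4)$ in the vector $\hat a^*_{k,\sigma}\Psi$. On average over $k$, it converges to the Cauchy law with centre $\re\Sigma$ and half-width $-\im\Sigma$. The relative precision $o((k_Fa)^2)$ is that of the Huang-Yang formula, and the potential enters only through $a$.
\item[(ii)] As $x\downarrow1$, Eq.~(\ref{eq:ImSigma}) gives $-\im\Sigma(x)\sim\frac2\pi(x-1)^2$. The real part of the integral (\ref{eq:Sigma}) was evaluated in \cite{Ga}, see also \cite[Section 11]{FW}:
\[
\re\Sigma(x)=\frac4{15\pi^2}(11-2\log2)-\frac{16}{15\pi^2}(7\log2-1)(x-1)+o(x-1)\;.
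\]
With $m/m^*=(2k_F)^{-1}\partial_{|k|}\re E$ at $|k|=k_F$, this gives (\ref{eq:mass}). We do not use this evaluation in the proof.
\item[(iii)] The support of $w$ can be arbitrarily small and arbitrarily close to the Fermi surface, but it is fixed as $\mu\to0$. We make no claim about the limit $|k|\to k_F$ at fixed density, where pairing is expected to intervene \cite{KL}. We also do not treat individual momenta, holes, or hard cores.
\end{itemize}
\end{remark}

\section{Preliminaries}\label{sec:pre}

We measure lengths in units of $\mu^{-1/2}$. Then $\mu=1$, and the rescaled potential, still called $V$, has scattering length
\[
\lambda=a\sqrt\mu\ll1\;.
\]
Its range and its integral are $O(\lambda)$, and its derivatives are bounded by powers of $1/\lambda$. Since $G_\sigma$ and $\rho$ are expectations of translation invariant operators, it will suffice to consider $\Psi$ with definite momentum. We denote by $\bP$ the total momentum, shifted so that $\bP\Psi=0$.

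\subsection{Heuristics}

The added particle decays into two particles and a hole, at a rate of order $\lambda^2$. For times $t\sim\lambda^{-2}$ the products decay in turn, and they might recombine. We do not try to show that recombination is rare. Each product has less energy than the original particle, so it is slower. A particle rebuilt from the products therefore lags behind the free trajectory. Once the free phase is removed, the Green function is the Fourier transform, in the variable $|k|$, of a function supported on a half-line. It extends to $\im|k|>0$, where the lag is exponentially damped and only short times matter. Averages over $k$ can be computed there, by shifting the contour.

The mechanism is easiest to see for an impurity, coupled to the gas by a potential $W$. At total momentum $k\mathbf e$, with $|\mathbf e|=1$, its Hamiltonian minus $k^2$ is
\begin{equation}\label{eq:A}
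\bA+W-2k\,\mathbf e\cdot\bP\;,\qquad\bA:=K+|\bP|^2\ge0\;.
\end{equation}
If $\bA+W\ge0$, this operator divided by $k$ has nonpositive imaginary part for $\im k>0$, so its resolvent is analytic. For identical fermions this picture applies as long as the particle has lost little energy, since it can then be recognized by its speed. All other processes will be collected in a memory kernel, which is supported in a strictly slower cone.

\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item We take $\lambda$ small and $L\ge L_0(\lambda)$, and replace Riemann sums by integrals. All bounds are uniform in $L$ and $\Psi$. Spin indices are often omitted, $f_x=f(\cdot-x)$, and $A^\sharp$ is $A$ or $A^*$.
\item We set $R=\lambda^{-\varepsilon}$ and $\ell=\lambda^{-100}$. A quantity is {\it moderate} if it is at most $R^C$, and $O_R(X)$ means $O(R^CX)$. The exponents of $R$ never depend on $\varepsilon$. Finitely many of them occur, and $\varepsilon>0$ is chosen last, small enough.
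\item An error is {\it negligible}, written $\approx$, if it is $O(\lambda^m)$ for any prescribed $m$. Some operators constructed below depend on $m$; this affects multiplicative constants, but not the exponents of $R$. Negligible errors can be integrated over regions of size $\lambda^{-C}$.
\item An operator is {\it supported} in a region if it is built from the fields in that region. It is {\it local} if it is bounded and supported in a ball of moderate radius. A {\it test function} is a translate of a function $f$ with $\hat f$ supported in $|p|\le R^C$ and $|\partial^\alpha\hat f|\le C_\alpha R^{C(1+|\alpha|)}$. Then $a(f)$ is local, up to a negligible error.
\item The function $\chi:\mathbb R\to[0,1]$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We denote by $\delta^b$ the function with Fourier transform $\chi(|p|/b)$.
\item We set $\Pi_M=\one(K\le M)$, $\cL A=[A,K]$ and $\tau_t(A)=e^{itK}Ae^{-itK}$. If $F(\Omega)=\int dt\,\check F(t)e^{-it\Omega}$, then $F(\cL)A=\int dt\,\check F(t)\tau_t(A)$ lowers the energy by an amount in $\operatorname{supp}F$.
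\end{itemize}

\subsection{A priori estimates}

Let $\varrho(x)=\sum_\sigma a^*_{x,\sigma}a_{x,\sigma}$, and let $\mathbf a^n\Phi$ be the $\mathcal F$-valued function $a_{x_1}\cdots a_{x_n}\Phi$. The anticommutation relations give
\begin{equation}\label{eq:pull}
\mathbf a^nK=(K-\Delta-n+U_n)\,\mathbf a^n\;,\qquad U_n=\sum_{i<j}V(x_i-x_j)+\sum_i(V*\varrho)(x_i)\ge0\;.
\end{equation}

\begin{lemma}[Pointwise bounds]\label{lem:point}
For $1\le M\le\lambda^{-C}$,
\begin{equation}\label{eq:point}
\|a_{x_1}\cdots a_{x_n}\Pi_M\|\le C_nM^{3n/4}\;.
\end{equation}
Each derivative of $a_{x_1}\cdots a_{x_n}\Pi_M$ is bounded by a power of $1/\lambda$. The same holds if $K$ is replaced by $\cH+n_0$ on the subspace $\cN\le n_0$, with multiplicative constants depending on $n_0$.
\end{lemma}

\begin{proof}
Let $w=\frac12e^{-\sqrt M|x-y|}$ and $\bar w=\sqrt{1-w^2}$. Given a state, its localization by $\bar w$ is a state on $\mathcal F$ whose reduced density matrices are multiplied by $\bar w$ in each variable \cite{Le}. The expectation of $K$ in the localized state is nonnegative. As $V\ge0$, the IMS formula yields
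\begin{equation}\label{eq:locN}
K\ge\dG\big(w(-\Delta-3M)w\big)\ge M\dG(w^2)-\operatorname{tr}w(4M+\Delta)_+w\ge M\dG(w^2)-CM\;.
\end{equation}
Let $W_n=\prod_{i\le n}w_i(x_i)$, with arbitrary centres $y_i$, and $m_n=\|W_n\mathbf a^n\Pi_M\|$. We apply (\ref{eq:pull}) to a unit vector $\Phi=\Pi_M\Phi$ and pair with $W_n^2\mathbf a^n\Phi$. Since $|\nabla W_n|^2\le nMW_n^2$, we get $\|K^{1/2}W_n\mathbf a^n\Phi\|^2\le C_nMm_n^2$. By (\ref{eq:locN}), $m_{n+1}\le C_nm_n$, so $m_n\le C_n$.

Next, (\ref{eq:pull}), the Trotter formula and $K+U_n\ge0$ give the pointwise inequality
\[
\|\mathbf a^n\Phi\|_{\mathcal F}\le e^{n}\,e^{\Delta/M}\|\mathbf a^ne^{K/M}\Phi\|_{\mathcal F}\;.
\]
The Cauchy-Schwarz inequality with the weight $W_n$ proves (\ref{eq:point}) at $(y_1,\dots,y_n)$. Finally,
\[
\mathbf a^n\Phi=(K-\Delta+1)^{-1}\big(\mathbf a^n(K+n+1)\Phi-U_n\mathbf a^n\Phi\big)\;.
\]
The kernel of $\nabla(K-\Delta+1)^{-1}$ has integrable norm. By normal ordering, derivatives of $U_n\mathbf a^n\Phi$ are controlled by those of $\mathbf a^j\Phi$ with $j\le n+2$. The bound on derivatives follows by induction on their order. For $\cN\le n_0$ the proof is the same, the bound on $\dG(w^2)$ being trivial.
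\end{proof}

\begin{lemma}[High energy tails]\label{lem:tail}
If $M\ge1$ and $b$ are moderate and $b^2\ge RM$, then
\[
\|(a_x-a(\delta^b_x))\Pi_M\|+\|(1-\Pi_{b^2})a_x\Pi_M\|\le C\lambda M^{3/2}b^{-1/2}\;.
\]
\end{lemma}

\begin{proof}
By (\ref{eq:pull}), with $\mathbf a=\mathbf a^1$,
\[
\mathbf a\Phi=e^{-(K-\Delta-1)/M}\mathbf a\,e^{K/M}\Phi-\int_0^{1/M}ds\,e^{-s(K-\Delta-1)}(V*\varrho)\,\mathbf a\,e^{sK}\Phi\;.
\]
Eq.~(\ref{eq:point}), whose proof works for all $M\ge1$, implies $\|e^{-sK/2}a_y^*\|\le Cs^{-3/4}$. So the integrand is pointwise $O(\lambda M^{3/2}s^{-3/4})$. Either cutoff gives an extra factor $C_j(1+sb^2)^{-j}$, for any $j$, and makes the first term negligible.
\end{proof}

\section{Reduction to a weak local interaction}\label{sec:loc}

\subsection{From few particles to many}

A very small ball contains few particles, with high probability. The next lemma uses this to transfer few-body estimates to the infinite system, in operator norm.

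Let $r=R^{-c}$ with $c\ge1$, let $r^{-4}\le M\le\lambda^{-C}$, and $F\in C_c^\infty(\mathbb R)$. Let $A$ be a normal ordered polynomial in the fields, supported in a ball of radius $Cr$, that changes the particle number by $\nu\in\{0,-1\}$. Its kernels are smooth functions, or differential operators with smooth coefficients, and all their derivatives are bounded by powers of $1/\lambda$. Let $B$ be an operator with the same support and the same $\nu$, and $\|B\|\le\lambda^{-C}$. Put $A^F=F(\cL/M)A$.

\begin{lemma}\label{lem:glue}
There are constants $n_0$, $C'$ and an operator $Y$, supported in a ball of radius $C'r$, such that $(A^F-B-Y)^\sharp\,\Pi_{1/r}\approx0$ and, up to a negligible error,
\begin{equation}\label{eq:Ybd}
\|Y\|\le C'\max_\sharp\big\|(A^F-B)^\sharp\,\one(\cN\le n_0,\ \cH\le C'M)\big\|\;.
\end{equation}
\end{lemma}

\begin{proof}
We mollify the kernels of $A$ on a scale given by a high power of $\lambda$. By Lemma \ref{lem:point}, the change in $A^\sharp$, and hence in $(A^F)^\sharp$, is negligible on the spectral subspaces in the statement. So we can assume $\|A\|\le\lambda^{-C}$, with $C$ independent of $n_0$. All balls below are concentric.

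\step{Finite propagation.} Let $\cK$ be either $K$, or $\cH+n_0+1$ on the subspace $\cN\le n_0+1$. It is a nonnegative Schr\"odinger operator. Thus $\cos(t\sqrt\cK)$ is a contraction, and it propagates with speed one in configuration space, for any number of particles. For $g\in C_c^\infty$, we write $g(\cK/M)$ as a superposition of the $\cos(t\sqrt\cK)$, as in \cite{CGT}. Since $r\sqrt M\ge1/r$, the times $|t|\ge r/10$ are negligible. Up to this error, $g(\cK/M)$ moves particles by less than $r/10$, and only sees the coefficients of $\cK$ within that distance. The same applies to the factors in square brackets in
\begin{equation}\label{eq:AF}
A^Fg(\cK/M)=\int dt\,\check F(t)\,\big[e^{it\cK/M}g_1(\cK/M)\big]\,A\,\big[e^{-it\cK/M}g(\cK/M)\big]\;,
\end{equation}
where $g_1\in C_c^\infty$ equals $1$ on $\operatorname{supp}g-\operatorname{supp}F$.

\step{Decoupling across an empty shell.} Consider a spherical shell of thickness $r$ and radius $O(r)$. Suppose that it surrounds the supports of $A$ and of an operator $A'$, which has the same $\nu$ and is bounded by $\lambda^{-C}$ times a power of the local particle number. Let $\mathsf E$ project on the configurations with no particle in the shell and at most $n+\nu$ particles inside. We claim that, for $M_1\ge M$ of order $M$,
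\begin{equation}\label{eq:shell}
(A^F-A')\,\one(\cN\le n,\ \cH\le4M_1)\approx0\quad\Longrightarrow\quad\mathsf E\,(A^F-A')\,\one(\cK\le M_1)\approx0\;.
\end{equation}
To see this, exclude the particles from the middle fifth of the shell, by Dirichlet conditions. As $r\gg\lambda$, this turns $\cK$ into $\cK_{\rm in}+\cK_{\rm out}\ge0$, where $\cK_{\rm in}$ is the Dirichlet realization of $\cH$ in the inner ball. That ball is small, so $\cK_{\rm in}\ge0$. Taking it empty, we find $\cK_{\rm out}\ge0$. By finite propagation,
\begin{equation}\label{eq:dec}
\mathsf E(A^F-A')\chi(\cK/M_1)\approx\mathsf E(A^F_{\rm in}-A')\chi\big((\cK_{\rm in}+\cK_{\rm out})/M_1\big)\;,
\end{equation}
where $A^F_{\rm in}$ is defined with the dynamics of $\cK_{\rm in}$. By positivity, we can insert $\chi(\cK_{\rm in}/2M_1)$ before the last factor. The operator $(A^F_{\rm in}-A')\chi(\cK_{\rm in}/2M_1)$ acts on the inner particles only, so we may estimate it in the absence of outer ones. We then use finite propagation again to remove the Dirichlet conditions, and we are left with $\mathsf E(A^F-A')\chi(\cH/2M_1)$ on $\cN\le n$. This proves (\ref{eq:shell}). The same argument applies to the adjoints, with $-\nu$ in place of $\nu$.

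\step{Construction of $Y$.} Let $M_n=12^{n_0-n}M$ and $A_{-1}=B$. We construct $A_n$, supported in a ball of radius $r_n=O(r)$, such that
\begin{equation}\label{eq:ind}
(A^F-A_n)\,\one(\cN\le n,\ \cH\le M_n)\approx0\;,\qquad(A^F-A_n)^*\,\one(\cN\le n+\nu,\ \cH\le M_n)\approx0\;.
\end{equation}
Let $Z$ be the restriction of $A^F-A_{n-1}$ to $\cN=n$, and $\chi_n=\chi(\cH/M_n)$. Consider a configuration of at most $n$ particles, one of which lies beyond the radius $r_{n-1}+nr$. One of the $n$ shells in between is empty, and it separates that particle from the centre. By (\ref{eq:shell}) and the induction hypothesis, the images of $Z\chi_n$ and $Z^*\chi_n$ are negligible on such configurations. By finite propagation, the incoming configurations are confined as well. Hence
\[
Z\chi_n+\chi_nZ(1-\chi_n)=Z-(1-\chi_n)Z(1-\chi_n)
\]
agrees, up to a negligible error, with its compression $y_n$ to the configurations in a ball of radius $r_n=O(r)$. Let $Y_n$ be the normal ordered monomial with $n$ annihilation operators that equals $y_n$ on $\cN=n$. It vanishes for $\cN<n$, so $A_n=A_{n-1}+Y_n$ satisfies (\ref{eq:ind}). By induction, $\|y_n\|$ is bounded by the right-hand side of (\ref{eq:Ybd}).

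\step{Conclusion.} Consider the ball of radius $r_{n_0}+n_0r$. If it contains fewer than $n_0$ particles, one of the $n_0$ shells outside the radius $r_{n_0}$ is empty. On these configurations $(A^F-A_{n_0})^\sharp\Pi_{1/r}\approx0$, by (\ref{eq:shell}) with $\cK=K$.

Let $\cN'$ count the particles in the same ball, enlarged by $r$. By (\ref{eq:point}), its $j$-th factorial moment on the range of $\Pi_{1/r}$ is at most $C_jr^{3j/2}$. By finite propagation, the remaining configurations contribute at most
\[
C'\lambda^{-C}\big\|(\cN'+1)^{n_0}\one(\cN'\ge n_0-1)\Pi_{1/r}\big\|\le C'\lambda^{-C}r^{3(n_0-1)/4}\;,
\]
which is negligible for $n_0$ large. For the same reason we can replace $A_{n_0}-B$ by the bounded operator $Y=(A_{n_0}-B)\one(\cN'\le n_0)$.
\end{proof}

To use (\ref{eq:Ybd}) we need few-body estimates. Write $\cH=\cH_0+\mathcal V$, with $\mathcal V$ the interaction, and restrict to $\cN\le n_0$. Since $\int V\le C\lambda$, we have $\|\mathcal V^{1/2}(\cH_0+M)^{-1}\|^2\le C\lambda M^{-1/2}$. The same holds with $\cH$ in place of $\cH_0$, because on the unsymmetrized space its resolvent kernel is dominated by the free one. The resolvent identity and the Helffer-Sj\"ostrand formula then give, for $g\in C_c^\infty$, $M$ moderate and $X=g(\cH/M)-g(\cH_0/M)$:
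\begin{equation}\label{eq:few}
\|X\|+\|(\cH_0+M)^{1/2}X\|^2+\|\mathcal V^{1/2}g(\cH/M)\|^2=O_R(\lambda)\;.
\end{equation}

\subsection{The effective Hamiltonian}

\begin{proposition}\label{prp:eff}
Let $r=R^{-c}$, $c\ge1$. There is a self-adjoint operator
\[
\Keff=\Kout+\int_{|x|\le6\ell}dx\,(q_x+W_x)\;,\qquad\|\Keff\|\le C\ell^5\;,\qquad(K-\Keff)\Pi_{1/r}\approx0\;.
\]
Here $\Kout$ is even and supported in $|x|\ge5\ell$. The operators $q_x$, $W_x$ are translates of local, self-adjoint, number conserving operators, and $W_x=O_R(\lambda)$. The operator $q_x$ is quadratic, with moderate norm. Its integral over the torus is $\dG(\xi')$, with $\xi'(p)\approx(p^2-1)\chi(r^5p^2)^2$.
\end{proposition}

\begin{proof}
Let $u\ge0$ be a smooth bump of radius $r$, with $\int u=1$. Then $\cH=\int dx\,h_x$, where
\[
h_x=\dG(-\nabla\cdot u_x\nabla-u_x)+\frac12\int dydz\,u_x\Big(\frac{y+z}2\Big)V(y-z)a_y^*a_z^*a_za_y\;.
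\]
Let $M=r^{-4}$. If $t(p,p')$ is the momentum kernel of $-\nabla\cdot u\nabla-u$, let $q_0$ be the second quantization of
\[
\chi(r^5p^2)\,\chi\big((p^2-p'^2)/M\big)\,t(p,p')\,\chi(r^5p'^2)\;.
\]
The cutoffs vary on momentum scales at least $r^{-3/2}$. So we can truncate $q_0$ to the ball of radius $2r$, with a negligible error.

For $V=0$, the operators $q_0$ and $\chi(\cL/M)h_0$ agree on few-body states with energy $O(M)$. For $V\neq0$ they differ there by $O_R(\lambda)$, by (\ref{eq:AF}) and (\ref{eq:few}). Lemma \ref{lem:glue} gives $W_0=O_R(\lambda)$, which we can take self-adjoint, such that $\chi(\cL/M)h_x\approx q_x+W_x$ on the range of $\Pi_{1/r}$.

Now let $H_1=\int_{|x|\le7\ell}dx\,h_x$ and $F(\Omega)=(\chi(\Omega/2)-\chi(\Omega))/\Omega$. Then
\[
H_1-\chi(\cL/M)H_1=\sum_{j\ge0}\frac1{2^jM}F\Big(\frac\cL{2^jM}\Big)\cL H_1\;,\qquad\cL H_1=\int_{|x|\le7\ell<|y|}dxdy\,[h_x,h_y]\;.
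\]
The commutator vanishes unless $|x-y|\le Cr$. By Lemma \ref{lem:point}, the $j$-th term is $O(2^{-j}\lambda^{-C})$ on the range of $\Pi_{1/r}$, so we can stop the sum when $2^j$ is a large power of $1/\lambda$. Lemma \ref{lem:glue}, with $B=0$, replaces the remaining terms by a bounded self-adjoint operator supported near the sphere $|x|=7\ell$. Let $\Kout$ be the sum of this operator, of $K-H_1$ (Friedrichs extension), and of the terms $q_x+W_x$ with $6\ell<|x|\le7\ell$. This gives all the claims except the norm bound.

The $j$-fold commutator of $\Keff$ with $\Keff-\Kout$ only involves the $q_x+W_x$, and is $O(\ell^{4+j})$. Hence $\|\Kout^j\chi(\Keff/\ell)\|\le C_j\ell^{4j}$. Also, $(1-\chi(\Keff/\ell))\Pi_{1/r}$ is negligible, even after multiplication by $\Keff$. So we may replace $\Kout$ by $\Kout\chi(\Kout/\ell^5)$.
\end{proof}

We shall use the usual Lieb-Robinson bound \cite{LR,NSY} in the following form. Suppose that, in some region, a Hamiltonian is an integral of even local terms of moderate norm. Then the evolution of a local operator at time $|t|\le\lambda^{-3}$ is supported within distance $R^C(1+|t|)$, and depends only on the terms located there. This holds up to a negligible error, as long as that neighbourhood stays in the region.

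\subsection{Dressed fields}

We include the first order shift in the dispersion relation, and define fields in the interaction picture:
\[
\xi(p)=p^2-1+8\pi\lambda\rho_0\;,\quad\rho_0=\frac1{6\pi^2}\;,\qquad a_t(f)=\tau_t\big(a(e^{-it\xi}f)\big)\;,\quad J_t(f)=i\partial_ta_t(f)\;.
\]
For $F$ supported in $[-2,2]$, with $|F^{(j)}|\le C_jR^{Cj}$, let $a_F(f)=\int dt\,\check F(t)a_t(f)$. The component of $a_F$ with momentum $p$ lowers the energy by an amount in $\xi(p)+\operatorname{supp}F$.

\begin{proposition}\label{prp:field}
Let $f$ be a test function and $M$ be moderate. There is a local odd operator $Y=O_R(\lambda)$ such that $(a_F(f)-F(0)a(f)-Y)^\sharp\Pi_M\approx0$.
\end{proposition}

\begin{proof}
Only moderate times contribute to $a_F(f)$, and for these $g=e^{-it\xi}f$ is a test function. Take $r=R^{-c}$ with $c$ large, and $u$ as in the previous proof. Then $g=h*u$ with $h$ a test function, and in $a_F(f)$ we may replace $a(g)$ by $\chi(r^4\cL)a(g)$.

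We apply Lemma \ref{lem:glue} with $A=B=a(u)$, using (\ref{eq:AF}) and (\ref{eq:few}). Integrating against $h$, we find a local $Y'=O_R(\lambda)$ with $(\chi(r^4\cL)a(g)-a(g)-Y')^\sharp\Pi_M\approx0$. The operator $\chi(r^4\cL)a(g)$ changes the energy by at most $2r^{-4}$. Take $\Keff$ from Proposition \ref{prp:eff}, with $r^5$ in place of $r$. Then, on the range of $\Pi_M$,
\[
\tau_t\big(\chi(r^4\cL)a(g)\big)^\sharp\approx e^{it\Keff}(a(g)+Y')^\sharp e^{-it\Keff}\;.
\]
By the Lieb-Robinson bound, the right-hand side is local, up to a negligible error. By Duhamel's formula, it equals $a(f)^\sharp+O_R(\lambda)$.
\end{proof}

From now on we set
\begin{equation}
F(\Omega)=\chi(R\Omega)\;,\qquad\ta_t(f)=\int ds\,\check F(s)a_{t+s}(f)\;,\qquad\ta=\ta_0\;,\qquad\tilde J_t=i\partial_t\ta_t\;.
\end{equation}
Proposition \ref{prp:field} has three consequences, for test functions $f,g$ and moderate $M$.
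\begin{itemize}
\item[(F1)] For moderate $t$, both $(\ta_t(f)-a(f))^\sharp\Pi_M$ and $(a_t(f)-a(f))^\sharp\Pi_M$ are $O_R(\lambda)$. For the second bound, note that $a_t-\ta_t$ is a time translate of $a-\ta$. In particular, $a(f)^\sharp$ maps vectors of moderate energy to vectors of moderate energy, up to $O_R(\lambda)$.
\item[(F2)] If $\hat h$ is supported in a moderate ball and $\|h\|_1\le\lambda^{-C}\|h\|_2$, then $(\ta(h)-a(h))^\sharp\Pi_M$ and $\tilde J_0(h)^\sharp\Pi_M$ are $O_R(\lambda\|h\|_2)$. Indeed, distant translates $Y_x$ anticommute, so $X=\int\bar h(x)Y_x$ satisfies $\|X\|^2\le\|\{X,X^*\}\|=O_R(\lambda^2\|h\|_2^2)$.
\item[(F3)] For $|t|\le\lambda^{-3}$, we have $\{\tau_t(\ta(f)),\ta^*(g)\}\Pi_M\approx0$ if $f$, $g$ are centred at distance larger than $R^C(1+|t|)$. The same holds with $\tilde J_0$ in place of $\ta$. This uses Proposition \ref{prp:eff} and the Lieb-Robinson bound.
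\end{itemize}

\section{The Green function for short times}\label{sec:pert}

\subsection{The contact interaction}

Let $\bar\sigma$ be the spin opposite to $\sigma$. For a momentum cutoff $b$, we define
\begin{gather*}
J^b(f)=g_b\sum_\sigma\int dxdy\,\overline{f_\sigma(x)}\,\delta^b(y)\,a^*_{\bar\sigma}(\delta^b_x)\,a_{x-y/2,\bar\sigma}\,a_{x+y/2,\sigma}-8\pi\lambda\rho_0\,a(f)\;,\\
g_b=8\pi\lambda+(8\pi\lambda)^2\int\frac{dq}{(2\pi)^3}\frac{\chi(|q|/b)}{2q^2}\;,
\end{gather*}
and $J^b_t(f)=\tau_t(J^b(e^{-it\xi}f))$. For moderate $b$, the operator $J^b(f)$ is an integral of monomials in fields smeared with test functions, with total weight $O_R(\lambda)$. The next lemma, proved in Appendix \ref{app:contact}, is where the scattering length enters.

\begin{lemma}\label{lem:contact}
Let $f$ be a test function, $M$ moderate and $m\ge0$. If $b$ is a large enough power of $R$, then $\Pi_M(J_0(f)-J^b(f))\Pi_M=O(\lambda^2R^{-m})$.
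\end{lemma}

\subsection{Comparison with the free Fermi gas}

Let $v$ be the kernel of the projection on $\{\xi<0\}$, and $u=\delta-v$. The corresponding density per spin is $\rho_1=v(0)=\rho_0+O(\lambda)$. We write $c_x$ for either $a(u_x)$ or $a^*(v_x)$; these operators annihilate the free Fermi sea.

\begin{lemma}\label{lem:sea}
There is $\theta\in(0,\frac14]$ such that $\|c_x\Pi_e\|^2\le C(e+\lambda^{1+2\theta})$ for $0\le e\le1$.
\end{lemma}

\begin{proof}
\step{First bound.} By Lemma \ref{lem:tail}, the momenta $|p|\ge R$ contribute $O(\lambda)$ to $c_x\Pi_e$. The shell $|\xi|\le d_0$ contributes $O(d_0^{1/2})$, by the Pauli principle. We split the rest into smooth pieces $h_d$, supported in $d/2\le|\xi|\le2d$, with $d\ge d_0\ge8e$ dyadic.

Let $F_1=\chi(2R\,\cdot)$ and $F_d=\chi(8\,\cdot/d)$. As in (F2), replacing all the $a(h_d)$ by $a_{F_1}(h_d)$ costs $O_R(\lambda)$. Take $\sharp$ to be the adjoint for the pieces inside the Fermi ball. If $d>4/R$, then $a_{F_1}(h_d)^\sharp$ lowers the energy by more than $e$, so it annihilates $\Pi_e$. If $d\le4/R$, the same is true for $a_{F_d}(h_d)^\sharp$, and
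\[
a_{F_1}-a_{F_d}=\int dt\,k_d(t)\tilde J_t\;,\qquad\|k_d\|_1\le C/d\;,
\]
where $k_d$ is the Fourier transform of $(F_1-F_d)/\Omega$. Suppose that $\|\tilde J_0(h)^\sharp\Pi_e\|\le\lambda'\|h\|_2$ for $h$ as in (F2), with $\hat h$ supported near the Fermi surface. As $\|h_d\|_2^2\le Cd$, these pieces add up to $O(\lambda'd_0^{-1/2})$. Choosing $d_0=8e+\lambda'$, we get
\begin{equation}\label{eq:boot}
\|c_x\Pi_e\|^2\le C(e+\lambda')+O_R(\lambda^2)\;.
\end{equation}
By (F2), we can take $\lambda'=O_R(\lambda)$.

\step{Wick rule.} Consider a polynomial in fields smeared with test functions, at moderate times, between two projections $\Pi_e$. By (F1), we can let the fields evolve freely, with an error $O_R(\lambda)$. We then put the polynomial in normal order with respect to the Fermi sea. By (\ref{eq:boot}), it equals its free expectation up to $O_R((e+\lambda)^{1/2})$. The operator $J^b$ is already normal ordered, up to $O_R(\lambda^2)$. Hence, for moderate $t,s,b$ and $b'\ge Rb$, with $b$ large compared with the momenta in $f,g$:
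\begin{equation}\label{eq:wick}
\Pi_e\{J^b_t(f),J^{b'}_s(g)^*\}\Pi_e=(8\pi\lambda)^2\Big\langle f,\int\frac{dpdq}{(2\pi)^6}\chi\Big(\frac{|q|}b\Big)Ne^{-i(t-s)\Omega}\,g\Big\rangle\Pi_e+O_R\big(\lambda^2(e+\lambda)^{\frac12}\big)\;.
\end{equation}
The integral is a Fourier multiplier in the variable $k$ of (\ref{eq:Sigma}).

\step{Improved bound.} For $e\ge\lambda^{1/2}$ the lemma follows from (\ref{eq:boot}). Let $e\le\lambda^{1/2}$. In $\Pi_e\{\tilde J_0(h),\tilde J_0(h)^*\}\Pi_e$ all intermediate energies are moderate. We apply Lemma \ref{lem:contact} and (\ref{eq:wick}) to the kernel of this form, which has moderate range by (F3). The main term is the multiplier $(8\pi\lambda)^2(2\pi)^{-6}\int dpdq\,NF(\Omega)^2$. By Appendix \ref{app:Sigma}, it is $O(\lambda^2/R)$ near the Fermi surface. The error is $O_R(\lambda^{9/4})+O(\lambda^2/R)$. So (\ref{eq:boot}) holds with $\lambda'=C\lambda R^{-1/2}$. We run this argument with one fixed small value of $\varepsilon$, and take $\theta=\varepsilon/4$.
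\end{proof}

From now on $\theta$ is fixed, and $\varepsilon$ is free again. Recall (\ref{eq:A}), and let $Q_s=\one(\bA\le s^2)$. We define the matrix
\[
D_{\sigma\sigma'}(x)=\delta_{\sigma\sigma'}(\varrho(x)-\rho_0)-a^*_{x,\sigma'}a_{x,\sigma}\;.
\]

\begin{corollary}[Density fluctuations]\label{cor:dens}
We have $\rho=2\rho_1+O(\lambda^{1+\theta})$ and, for $s\le1$,
\[
\big\|Q_s\big(D(0)-(\rho_1-\rho_0)\big)Q_s\big\|\le C(s+\lambda)^{1+\theta}\;.
\]
\end{corollary}

\begin{proof}
We can assume $s\ge\lambda$. We write $a^*_{0,\sigma'}a_{0,\sigma}-\rho_1\delta_{\sigma\sigma'}$ in terms of the $c_0$. The terms $c^*c$ are $O(s^{1+2\theta})$, by Lemma \ref{lem:sea}. The term $a^*(v_0)a(u_0)$ can only transfer a momentum $2s$, so we may restrict $v$ to momenta within $2s$ of the Fermi surface. Then $\|a^*(v_0)\|\le Cs^{1/2}$, and this term is $O(s^{1+\theta})$. The same holds for its adjoint.
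\end{proof}

\subsection{Second order expansion}

Let us introduce the multiplier
\[
m_t(k)=(8\pi)^2\int\frac{dpdq}{(2\pi)^6}\Big(\frac{n(p)}{2q^2}-N\,\frac{1-F(\Omega)^2e^{-it\Omega}}\Omega\Big)\;.
\]
Since $(1-\frac\eta{\eta+i\Omega})/\Omega=1/(\Omega-i\eta)$, and $F=1$ for $|\Omega|\le1/R$, we have for bounded $k$
\begin{equation}\label{eq:mbar}
\eta\int_0^\infty dt\,e^{-\eta t}m_t(k)=\Sigma(|k|,i\eta)+O_R(\eta)\;.
\end{equation}

\begin{proposition}\label{prp:second}
Let $f,g$ be test functions, $M$ and $t$ moderate, $e\le1$ and $m\ge0$. Between two projections $\Pi_M$,
\begin{equation}\label{eq:norm}
\{\ta(f),\ta^*(g)\}=\langle f,g\rangle+O_R(\lambda^2)\;.
\end{equation}
Between two projections $\Pi_e$, with $D(f,g)=\int dx\,\overline{f(x)}\cdot D(x)g(x)$,
\begin{equation}\label{eq:second}
\begin{split}
i\partial_t\{\ta_t(f),\ta^*(g)\}={}&8\pi\lambda\int ds\,\check F(s-t)\,\tau_s\big(D(e^{-is\xi}f,e^{-is\xi}g)\big)+\lambda^2\langle f,m_tg\rangle\\
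&+O(\lambda^2R^{-m})+O_R\big(\lambda^2(e+\lambda)^{1/2}\big)\;.
\end{split}
\end{equation}
The exponent of $R$ in the last term depends on $m$.
\end{proposition}

\begin{proof}
By the anticommutation relations at equal times,
\[
\{a_t(f),a_s^*(g)\}+\{a_s(f),a_t^*(g)\}=2\langle f,g\rangle-\{(a_t-a_s)(f),(a_t-a_s)(g)^*\}\;.
\]
We integrate against $\check F(t)\check F(s)$ and use (F1). This gives (\ref{eq:norm}).

The left-hand side of (\ref{eq:second}) is $\int ds\,\check F(s-t)\{J_s(f),\ta^*(g)\}$, and only moderate $s$ matter. Here $J_s$ acts between states of moderate energy. By Lemma \ref{lem:contact}, we can replace it by $J^b_s$. We then insert
\begin{equation}\label{eq:insert}
\ta^*(g)=a_s^*(g)-i\int ds'\,\check F(s')\int_{s'}^sdu\,J_u(g)^*\;.
\end{equation}

The first term gives an anticommutator at equal times, which is quadratic in the fields. By Lemma \ref{lem:tail}, removing its cutoffs costs $O(\lambda^2R^{-m})$ for $b$ large. What remains is $g_b(D+\rho_0)-8\pi\lambda\rho_0$, paired with the evolved test functions. By Lemma \ref{lem:sea}, up to the last error in (\ref{eq:second}) this is
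\[
8\pi\lambda D+(8\pi\lambda)^2\int\frac{dpdq}{(2\pi)^6}\chi\Big(\frac{|q|}b\Big)\frac{n(p)}{2q^2}\;.
\]

By (F1), the second term in (\ref{eq:insert}) and its adjoint are $O_R(\lambda)$ on the range of $\Pi_e$. Also, $J_s^b(f)^\sharp\Pi_e$ has moderate energy up to $O_R(\lambda^2)$. So, with an error $O_R(\lambda^3)$, Lemma \ref{lem:contact} replaces $J_u$ by $J_u^{b'}$. Eq.~(\ref{eq:wick}) then gives the multiplier
\[
-(8\pi\lambda)^2\int\frac{dpdq}{(2\pi)^6}\chi\Big(\frac{|q|}b\Big)N\,\frac{1-F(\Omega)e^{-is\Omega}}\Omega\;.
\]

We add the two contributions. For $|q|\ge b$ we have $N=n(p)$ and $F(\Omega)=0$, so the integrand is $n(p)O(R^C|q|^{-4})$. Hence the cutoff can be removed, with an error $O(\lambda^2R^{-m})$. Integrating over $s$ concludes the proof.
\end{proof}

\section{The memory equation}\label{sec:mem}

Fix $k_0>1$, $\delta=(k_0-1)/100$ and $E=\xi(k_0-3\delta)$, so that $\xi(k_0+\delta)\le1.1E$. We call a vector {\it soft} if it lies in the range of $\Pi_{E/4}$. From now on, $f$ is the function with $\hat f(p)=\chi(4(|p|-k_0)/\delta)$.

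\subsection{Separating the fast particle}

The operators $\ta(f_x)$ detect a fast particle, and they annihilate soft vectors. But they do not satisfy exact anticommutation relations. To remedy this, we transfer the fast particle to an auxiliary species of spin $1/2$ fermions.

We denote its annihilation operators by $d(\cdot)$, its vacuum by $|0\rangle$ and its second quantization by $\dG'$. We identify $\mathcal F$ with $\mathcal F\otimes|0\rangle$, and set $d_x=d(\delta^{3R^3}_x)$. Let $\vartheta$ be a radial test function such that $0\le\hat\vartheta\le\pi/2$, and
\[
\hat\vartheta(p)=\pi/2\quad\text{for }k_0-\delta\le|p|\le R^3\;,\qquad\operatorname{supp}\hat\vartheta\subset\{k_0-2\delta\le|p|\le2R^3\}\;.
\]
Let $\omega=\delta^{\lambda/2}*\one(|x|\le7\ell/2)$. Then $\omega\approx1$ for $|x|\le3\ell$, and $\omega$ has negligible tails for $|x|\ge4\ell$. We define
\begin{equation}
\mathcal B=\int dx\,\omega(x)\big(d_x^*\,\ta(\vartheta_x)-\text{h.c.}\big)\;.
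\end{equation}
Let $\mathcal A_e$ be the subspace on which all auxiliary momenta satisfy $|p|\ge k_0-3\delta$, and $K+\dG'(\xi)\le e$. For $e\le3E/2$ there is at most one auxiliary particle in $\mathcal A_e$. If there is one, then $K\le e-E$.

\begin{lemma}\label{lem:swap}
Let $e\le1.4E$ and $|s|\le1$. Up to negligible errors, $e^{s\mathcal B}$ maps $\mathcal A_e$ into $\mathcal A_{e+o(1)}$. It fixes soft vectors. Moreover, let $\psi(x)$ be a normalized function with soft values, supported in $|x|\le\ell$, with momenta in $||p|-k_0|\le\delta/4$ up to a negligible error. Then
\begin{equation}\label{eq:swap}
e^{-\mathcal B}\int dx\,d_x^*\psi(x)=\int dx\,\ta^*(f_x)\psi(x)+O_R(\lambda^2)\;.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\mathcal B$ preserves the constraint on auxiliary momenta, and changes $K+\dG'(\xi)$ by at most $3/R$. It annihilates soft vectors, since $\ta(\vartheta_x)\Pi_{E/2}=0$.

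On $\mathcal A_{3E/2}$, it only connects the sectors with zero and one auxiliary particle. On the latter, $-\mathcal B^2$ has kernel $\omega(x)\{\ta(\vartheta_x),\ta^*(\vartheta_y)\}\omega(y)$. By (\ref{eq:norm}), (F3) and the Schur test, it equals $\omega\hat\vartheta^2\omega+O_R(\lambda^2)$. So $\mathcal B$ is bounded by a constant on $\mathcal A_{1.45E}$. Taylor's formula for $e^{s\mathcal B}$, at order $R^{1/2}$, proves the first claim.

For $X=\int d_x^*\psi(x)$, the same computation gives $\mathcal B^2X=-(\pi/2)^2X+O_R(\lambda^2)$. Solving the resulting differential equation for $e^{-s\mathcal B}X$, we get $e^{-\mathcal B}X=-\frac2\pi\mathcal BX+O_R(\lambda^2)$. This is (\ref{eq:swap}).
\end{proof}

We give the auxiliary particles a {\it slow} dispersion relation. Let $\xi_{\rm s}\in C_c^\infty$ be radial, with
\[
\xi_{\rm s}(p)=p^2-1\quad\text{for }|p|\le k_0-\delta\;,\qquad|\nabla\xi_{\rm s}|\le2k_0-\delta\;.
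\]
The operator $K+\dG'(\xi_{\rm s})$ preserves $\mathcal A_e$. On this subspace we make three replacements, with negligible errors. First, we replace $K$ by $\Keff$, with $r=1/R$. Second, we cut off $\dG'(\xi_{\rm s})$ at $|x|=5\ell$, which the auxiliary particles do not reach in time $\lambda^{-3}$. Third, in $\mathcal B$ we replace $\ta$ by $a+Y$, as in Proposition \ref{prp:field}, and drop the negligible tails; we call $S$ the exponential of the resulting operator. Let
\[
\hat H=S\big(\Keff+\dG'(\xi_{\rm s})\big)S^*\;.
\]

Without the terms $Y$, and for $|x|\le3\ell$, the unitary $S$ rotates the two species by the angle $\hat\vartheta(p)$. At each $p$, either this angle is $\pi/2$ or $\xi'(p)\approx\xi_{\rm s}(p)$. So the rotation exchanges the two dispersion relations. By Duhamel's formula and the Lieb-Robinson bound, after dropping negligible terms,
\begin{equation}\label{eq:hatH}
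\hat H=\dG(\xi_{\rm s})+\dG'(\xi')+\int dx\,\hat W_x\qquad\text{in the region }|x|\le2\ell\;.
\end{equation}
That is, the two sides differ by an operator supported outside this region. The $\hat W_x$ are translates of an even, local, self-adjoint operator of size $O_R(\lambda)$. The norm of $\hat H$ is $O(\ell^5)$. By Lemma \ref{lem:swap},
\begin{equation}\label{eq:soft}
\hat H\Phi\approx K\Phi\qquad\text{for soft }\Phi\;.
\end{equation}

\subsection{The equation for the fast particle}

We fix the spin $\sigma$ of the added particle, and regard $\Psi$ as a vector in $\mathbb C^2\otimes\mathcal F$. For $0\le t\le\lambda^{-3}$, Lemma \ref{lem:swap} shows that $e^{-it\hat H}d^*(f)\Psi$ lies in $\mathcal A_{\xi(k_0+\delta)}$, up to a negligible error. Therefore
\begin{equation}
e^{-it\hat H}d^*(f)\Psi\approx\Phi_0(t)+\int dx\,d_x^*\psi_x(t)\;,\qquad\psi_x(t)=\langle0|d_xe^{-it\hat H}d^*(f)\Psi\;,
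\end{equation}
where $\Phi_0(t)$ is the component in $\mathcal F$. Up to negligible errors, $\psi_x(t)$ is soft, and has momenta $|p|\le k_0+\delta$ as a function of $x$. It is also supported in $|x|\le\lambda^{-4}$, by (\ref{eq:soft}) and the Lieb-Robinson bound.

By (\ref{eq:hatH}), for $|x|\le\ell$ the operator $j_x=[d_x,\hat H]-((\xi'+8\pi\lambda\rho_0)d)_x$ is $O_R(\lambda)$, and local up to a negligible error. We define the following operators on $\mathcal F$:
\[
K'=\langle0|\hat H|0\rangle\;,\qquad j_x^0=\langle0|j_x|0\rangle=\langle0|d_x\hat H|0\rangle\;,\qquad W_{xy}=\langle0|\{j_x,d_y^*\}|0\rangle\;.
\]
The two components of the Schr\"odinger equation are
\[
i\partial_t\psi_x\approx\big((K+\xi)\psi\big)_x+\int dy\,W_{xy}\psi_y+j_x^0\Phi_0\;,\qquad i\partial_t\Phi_0\approx K'\Phi_0+\int dy\,j_y^{0*}\psi_y\;.
\]
Since $\Phi_0(0)=0$, we obtain, with $M_{xy}(t)=j_x^0e^{-itK'}j_y^{0*}$:
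\begin{equation}\label{eq:memory}
i\partial_t\psi_x\approx\big((K+\xi)\psi\big)_x+\int dy\,W_{xy}\psi_y-i\int_0^tds\int dy\,M_{xy}(t-s)\psi_y(s)\;.
\end{equation}

By (\ref{eq:soft}), soft vectors satisfy $j_x^0\Phi\approx0$ and $K'\Phi\approx K\Phi$. So, between soft vectors,
\[
M_{xy}(t)\approx e^{-itK}\{e^{itK'}j_x^0e^{-itK'},j_y^{0*}\}\;.
\]
In the central region, $K'$ is a weak local perturbation of $\dG(\xi_{\rm s})$. Lemma \ref{lem:LR} thus gives the key estimate
\begin{equation}\label{eq:cone}
\Pi_{E/4}M_{xy}(t)\Pi_{E/4}\approx0\qquad\text{for }|x-y|\ge(2k_0-\delta/2)t+R^C\;.
\end{equation}

\subsection{Fixing the total momentum}

Let $\mathcal S=\mathbb C^2\otimes\operatorname{Ran}\one(K\le E/4,\ |\bP|\le3k_0)$. Consider the kernels $W_{xy}$, $M_{xy}(t)$ and $\mathcal G_{xy}(t)=\ta(f_x)e^{-itK}\ta^*(f_y)$, between soft vectors and for $|x|,|y|\le\ell$. Up to negligible errors, each of them is translation covariant and has range at most $\lambda^{-4}$. For such a kernel $X_{xy}$ we define the operator on $\mathcal S$
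\[
X(k)=\int dy\,X_{0y}\,e^{iy\cdot(k-\bP)}\;.
\]
The integral is restricted to the range of the kernel. This is a moderate ball for $W$, the cone (\ref{eq:cone}) for $M$, and the ball in (F3) for $\mathcal G$.

For real $k$ and $\Phi\in\mathcal S$, let $\Phi^k(x)=\ell^{-3/2}\phi(x/\ell)e^{ix\cdot(k-\bP)}\Phi$, where $\phi$ is smooth, normalized and supported in the unit ball. As $\ell=\lambda^{-100}$, for unit vectors we have
\begin{equation}\label{eq:packet}
\langle\Phi_1,X(k)\Phi_2\rangle=\int dxdy\,\langle\Phi_1^k(x),X_{xy}\Phi_2^k(y)\rangle+O(\lambda^{50})\;.
\end{equation}

Similarly, let $\psi(k,t)=\int_{|x|\le\lambda^{-4}}dx\,e^{-ix\cdot(k-\bP)}\psi_x(t)$. This is the transform of the kernel $\langle0|d_xe^{-it\hat H}d^*(f_y)$, applied to $\Psi$. For $||k|-k_0|\le\delta$ it lies in $\mathcal S$, up to a negligible error.

We fix a unit vector $\mathbf e$, and write $k$ for $k\mathbf e$, where $k$ is now a complex number. All estimates are uniform in $\mathbf e$. For $\im\zeta\ge\lambda^2$, we set $\bW(k)=W(k)$ and
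\begin{gather*}
\bM(k,\zeta)=i\int_0^{\lambda^{-3}}dt\,e^{i(\xi(k)+\zeta)t}M(k,t)\;,\qquad\tilde\psi(k,\zeta)=i\int_0^{\lambda^{-3}}dt\,e^{i(\xi(k)+\zeta)t}\psi(k,t)\;,\\
\bT(k,\zeta)=\bA-2k\,\mathbf e\cdot\bP-\zeta+\bW(k)-\bM(k,\zeta)\;.
\end{gather*}

\begin{proposition}\label{prp:fibre}
There is $\kappa_0=R^{-C}$ such that the following holds for $|\re k-k_0|\le\delta/8$.
\begin{itemize}
\item[a)] The operators $\bW$, $\bM$ are analytic, and $\bW=O_R(\lambda)$ for $|\im k|\le\kappa_0$. For $0\le\im k\le\kappa_0$, both $\bM$ and $\partial_\zeta\bM$ are $O_R(\lambda^2(\im k+\lambda^2)^{-5})$.
\item[b)] For real $k$, we have $\bT\tilde\psi\approx\Psi$, $\|\im\bW\|\le\lambda^{40}$ and $\im\bM\ge-\lambda^{40}$.
\item[c)] For real $k$, $s\le R^{-2}$ and $0\le t\le\lambda^{-3}$,
\begin{equation}\label{eq:ident}
Q_s\psi(k,t)=Q_s\mathcal G(k,t)\Psi+O_R(\lambda^2)\;,\qquad Q_s\bW Q_s=8\pi\lambda\,Q_sD(0)Q_s+O_R(\lambda^2)\;.
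\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
\step{Proof of $a)$.} The kernel $W_{xy}$ is $O_R(\lambda)$, with moderate range. The kernel $M_{xy}(t)$ is $O_R(\lambda^2)$. On the cone (\ref{eq:cone}), for $\kappa_0$ small,
\[
\big|e^{i(\xi(k)+\zeta)t}e^{ik\mathbf e\cdot y}\big|\le Ce^{-(2\re k-2k_0+\delta/2)t\im k-\lambda^2t}\le Ce^{-(\frac\delta4\im k+\lambda^2)t}\;.
\]

\step{Proof of $b)$.} The equation is the transform of (\ref{eq:memory}), since $K+\xi(k\mathbf e-\bP)-\xi(k)=\bA-2k\,\mathbf e\cdot\bP$. By (\ref{eq:packet}), the matrix elements of $K+\xi(k\mathbf e-\bP)+\bW$ are those of $\hat H$ between the vectors $\int d_x^*\Phi^k(x)$. The matrix elements of $\bM$ are those of $(K'-\xi(k)-\zeta)^{-1}$ between the vectors $\int j_x^{0*}\Phi^k(x)$. Both $\hat H$ and $K'$ are self-adjoint.

\step{Proof of $c)$.} For $\Phi=Q_s\Phi$, the function $\Phi^k$ satisfies the assumptions of (\ref{eq:swap}). Together with (\ref{eq:packet}), this gives the first claim. It also identifies $K+\xi(k\mathbf e-\bP)+\bW$ with $i\partial_t\mathcal G(k,0)$, up to $O_R(\lambda^2)$, between two projections $Q_s$.

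Now $e^{it(K+\xi(k\mathbf e-\bP))}\mathcal G(k,t)$ is the transform of $\{\ta_t(f_x),\ta^*(f_y)\}$. We apply Proposition \ref{prp:second} at $t=0$. The operator $K+\xi(k\mathbf e-\bP)$ varies by less than $1/R$ on the range of $Q_s$. So the convolution with $\check F$ in (\ref{eq:second}) has no effect, and the second claim follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We shall use the maximum principle in thin rectangles. Let $I$ be a fixed interval, $h=R^{-C}$, and let $\mathsf u\le\lambda^{-C}$ be subharmonic on $I+i[0,h]$. Suppose that $\mathsf u\le b_0$ on the bottom and $\mathsf u\le b_1$ on the top, with $|b_j|\le\lambda^{-C}$. Seen from the middle half of $I$, the vertical sides have harmonic measure $O(e^{-c/h})$. So, there,
\begin{equation}\label{eq:max}
\mathsf u(k)\le b_0+(b_1-b_0)\im k/h\quad\text{up to a negligible error.}
\end{equation}
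Taking $\mathsf u=\log\|X\|$, we get the following.
\begin{itemize}
\item[(P)] Let $X$ be analytic and bounded by $\lambda^{-C}$, and suppose $\|X\|\le\beta$ on the bottom, with $\beta\ge\lambda^C$. Then $\|X\|\le2\beta$ for $\im k\le h/R$.
\end{itemize}
We use these facts in finitely many successive steps. Each time, we tacitly halve the interval around $k_0$.

\subsection{Analyticity in the momentum}

\begin{proposition}[Dispersion relation]\label{prp:disp}
There is $\kappa_1=R^{-C}$ such that $\bT(k,\zeta)$ is invertible for $0\le\im k\le\kappa_1$, $\im\zeta\ge\lambda^2$ and $|\zeta|\le R\im\zeta$. Moreover,
\begin{equation}\label{eq:coer}
\big\|(\im k\,\bA+\im\zeta)^{1/2}\,\bT(k,\zeta)^{-1}\,(\im k\,\bA+\im\zeta)^{1/2}\big\|\le C\;.
\end{equation}
\end{proposition}

\begin{proof}
For real $k$ and all $s\ge0$, we have
\begin{equation}\label{eq:Wsoft}
Q_s\bW(k)Q_s=O_R(\lambda(s+\lambda))\;.
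\end{equation}
For $s\le R^{-2}$ this follows from (\ref{eq:ident}) and Corollary \ref{cor:dens}, and for $s\ge R^{-2}$ from $\bW=O_R(\lambda)$. By (P) and Cauchy's estimate, it extends to $|\im k|\le\kappa_0/2R$, and also holds for $\partial_k\bW$.

Let $\Phi\in\mathcal S$ be normalized. We decompose it dyadically in $\bA^{1/2}$, starting from the scale $\lambda$, and pair each piece with the sum of the lower ones. This gives
\[
|\langle\Phi,\partial_k(k^{-1}\bW)\Phi\rangle|=O_R\big(\lambda\|(\bA+\lambda^2)^{1/2}\Phi\|\big)\;.
\]
Integrating from the real axis, where Proposition \ref{prp:fibre} b) applies,
\[
\im\langle\Phi,k^{-1}\bW\Phi\rangle\le\im k\,\Big(\frac{\langle\Phi,\bA\Phi\rangle}{2|k|^2}+R^C\lambda^2\Big)+\lambda^{40}\;.
\]

Next, $-\im\langle\Phi,k^{-1}\bM\Phi\rangle$ is harmonic in $k$. It is at most $\lambda^{40}$ on the real axis, and $O_R(\lambda^2)$ at $\im k=\kappa_0$. By (\ref{eq:max}), it is at most $R^C\lambda^2\im k+2\lambda^{40}$.

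Finally, $k^{-1}\bT=-2\mathbf e\cdot\bP+k^{-1}(\bA-\zeta+\bW-\bM)$, and the first term is self-adjoint. For $\kappa_1$ small enough, we conclude that
\[
-\im\langle\Phi,k^{-1}\bT\Phi\rangle\ge c\,\langle\Phi,(\im k\,\bA+\im\zeta)\Phi\rangle\;,
\]
which implies the claim.
\end{proof}

\subsection{The Green function at complex momentum}

Let $\kappa=\kappa_1/R$ and $\zeta_0=8\pi\lambda(\rho_1-\rho_0)=O(\lambda^2)$. Let $\eta\le R^{-6}$ be a negative power of $R$, to be chosen. In this subsection, the exponents in $O_R$ do not depend on $\eta$. We first compute $\bT^{-1}$ at $\zeta=i\eta$, where only short times matter. Define
\begin{equation}
v(k)=-i\eta\,\bT(k,i\eta)^{-1}\Psi-\Psi\;,\qquad i\eta\,v(k)=\Sigma_\lambda(k)\Psi+v_\perp(k)\;,\qquad v_\perp\perp\Psi\;.
\end{equation}

\begin{lemma}\label{lem:v}
For real $k$ we have $\Sigma_\lambda(k)=\zeta_0+\lambda^2\Sigma(k,i\eta)+O_R(\lambda^2\eta)$. If $\eta$ is small enough, then for $0\le\im k\le\kappa$ and $s\le R^{-2}$,
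\begin{equation}\label{eq:vperp}
|\Sigma_\lambda(k)-\zeta_0|\le C\lambda^2\;,\qquad\|Q_sv_\perp(k)\|\le C\lambda(s+\lambda)^{1+\theta}+O_R(\lambda^2\eta)\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $k$ be real, $\mathbb B=\bA-2k\,\mathbf e\cdot\bP$ and $y(t)=e^{it\xi(k)}Q_s\mathcal G(k,t)\Psi$. By (\ref{eq:norm}), $y(0)=\Psi+O_R(\lambda^2)$. For $t\le R/\eta$ we transform (\ref{eq:second}), as in the proof of (\ref{eq:ident}), with $e=s^2$ and $m$ large. Using Corollary \ref{cor:dens}, we get
\[
(i\partial_t-\mathbb B)y(t)=(\zeta_0+\lambda^2m_t(k))\Psi+O\big(\lambda(s+\lambda)^{1+\theta}\big)+O(\lambda^2\eta)\;.
\]
The last error in (\ref{eq:second}) contributes $\lambda^2\eta^{-C}(s+\lambda^{1/2})$. For $\varepsilon$ small, it is absorbed in the first error above.

We take the Laplace transform at $i\eta$; the times $t>R/\eta$ are negligible. We use (\ref{eq:mbar}), (\ref{eq:ident}), $\tilde\psi\approx\bT^{-1}\Psi$, $\mathbb B\Psi=0$ and $\|\eta(\mathbb B-i\eta)^{-1}\|\le1$. The result is
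\[
i\eta\,Q_sv=(\zeta_0+\lambda^2\Sigma(k,i\eta))\Psi+O\big(\lambda(s+\lambda)^{1+\theta}\big)+O_R(\lambda^2\eta)\;.
\]
This proves the lemma for real $k$. By Proposition \ref{prp:disp} and (P), the bounds (\ref{eq:vperp}) extend to $\im k\le\kappa$.
\end{proof}

At complex momentum, we can pass from the scale $\eta$ to the scale $\lambda^2$.

\begin{lemma}\label{lem:top}
Let $\zeta=\zeta_0+\lambda^2z$, with $z$ fixed and $\im z\ge1$. If $\eta$ is small enough, then uniformly on $\im k=\kappa$,
\[
(\Sigma_\lambda(k)-\zeta)\,\langle\Psi,\bT(k,\zeta)^{-1}\Psi\rangle=1+o(1)\;.
\]
\end{lemma}

\begin{proof}
On this line, $\bM$ and $\partial_\zeta\bM$ are $O_R(\lambda^2)$. We have $v=-\bT(k,i\eta)^{-1}(\bW-\bM)\Psi$. By (\ref{eq:Wsoft}) and a dyadic decomposition, $(\kappa\bA+\eta)^{-1/2}(\bW-\bM)\Psi=O_R(\lambda)$. Hence, by (\ref{eq:coer}),
\begin{equation}\label{eq:vbd}
\|(\kappa\bA+\eta)^{1/2}v\|=O_R(\lambda)\;,\qquad\|v\|=O_R(\lambda\eta^{-1/2})\;.
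\end{equation}
Since $\bT(k,i\eta)(\Psi+v)=-i\eta\Psi$ and $\bT(k,\zeta)-\bT(k,i\eta)=i\eta-\zeta+O_R(\lambda^2\eta)$, we get
\begin{equation}\label{eq:quasi}
\bT(k,\zeta)(\Psi+v)=(\Sigma_\lambda-\zeta)\Psi+\mathcal E\;,\qquad\mathcal E=v_\perp+O_R(\lambda^2\eta)\;.
\end{equation}

Let us estimate $(\kappa\bA+\lambda^2)^{-1/2}v_\perp$. On $\bA^{1/2}>\eta^{1/3}$, Eq.~(\ref{eq:vbd}) gives $O_R(\lambda\eta^{1/6})$. On $\bA^{1/2}\le\eta^{1/3}$, we sum (\ref{eq:vperp}) over dyadic $s\ge\lambda$, and get $O_R(\lambda\eta^{\theta/3})$. Thus
\[
\|(\kappa\bA+\lambda^2)^{-1/2}\mathcal E\|=O_R(\lambda\eta^{\theta/3})\;.
\]
By (\ref{eq:coer}) and $\bA\Psi=0$, it follows that $\langle\Psi,\bT(k,\zeta)^{-1}\mathcal E\rangle=O_R(\eta^{\theta/3})$. We choose $\eta$ so that this tends to zero. The claim follows by applying $\langle\Psi,\bT(k,\zeta)^{-1}\,\cdot\,\rangle$ to (\ref{eq:quasi}).
\end{proof}

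All the exponents of $R$ are now fixed, and we choose $\varepsilon$.

\medskip
\noindent{\bf Conclusion: proof of Theorem \ref{thm:main}.} Let $\zeta=\zeta_0+\lambda^2z$, with $\im z$ larger than a suitable constant. Consider
\[
g(k)=\lambda^2\langle\Psi,\bT(k,\zeta)^{-1}\Psi\rangle-\frac{\lambda^2}{\Sigma_\lambda(k)-\zeta}\;.
\]
By (\ref{eq:coer}) and (\ref{eq:vperp}), $g$ is analytic and bounded by a constant for $0\le\im k\le\kappa$. By Lemma \ref{lem:top}, it is $o(1)$ at $\im k=\kappa$. If $w_1$ is smooth and supported near $k_0$, the Cauchy-Riemann equation gives
\[
\partial_y\int dk\,w_1(k)g(k+iy)=-i\int dk\,w_1'(k)g(k+iy)=O(1)\;.
\]
So $\int w_1g=o(1)$ on the real axis. Let $w\ge0$ be a smooth function on $\mathbb R^3$, supported near the sphere $|k|=k_0$. Integrating over $\mathbf e$ and using Lemma \ref{lem:v}, we obtain
\begin{equation}\label{eq:stiel}
\int_{\mathbb R^3}dk\,w(k)\,\lambda^2\langle\Psi,\tilde\psi(k,\zeta)\rangle=\int_{\mathbb R^3}dk\,\frac{w(k)}{\Sigma(|k|)-z}+o(1)\;.
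\end{equation}

Let $\phi_k(x)=\ell^{-3/2}\phi(x/\ell)e^{ik\cdot x}$. By (\ref{eq:ident}), (\ref{eq:packet}) and (F2),
\[
\langle\Psi,\psi(k,t)\rangle=\langle a_\sigma^*(\phi_k)\Psi,e^{-itK}a_\sigma^*(\phi_k)\Psi\rangle+O_R(\lambda)\;.
\]
The main term is an average of $e^{it}G_\sigma(p,t)$ over momenta $p$ at distance of order $1/\ell\ll\lambda^2$ from $k$. Let $\nu_p$ be the spectral measure of $\lambda^{-2}(K-\xi(p)-\zeta_0)$ in $\hat a^*_{p,\sigma}\Psi$. Then, up to $o(1)$, the left-hand side of (\ref{eq:stiel}) is the Stieltjes transform at $z$ of
\[
\nu=(2\pi/L)^3\sum_pw(p)\,\nu_p\;.
\]
The right-hand side is the Stieltjes transform of a mixture of Cauchy laws, with mass $\int w$. The mass of $\nu$ is at most $\int w+o(1)$. Hence $\nu$ converges weakly to this mixture, and the Fourier transforms converge locally uniformly.

By Corollary \ref{cor:dens}, $\xi(p)+\zeta_0+1=p^2+4\pi\lambda\rho+o(\lambda^2)$ and $k_F\to1$, uniformly in $\Psi$. So, uniformly for $0\le\lambda^2t\le2T$, and for every ground state,
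\[
\Big(\frac{2\pi}L\Big)^3\sum_pw(p)\,e^{i(p^2+4\pi\lambda\rho)t}G_\sigma(p,t)=\int dk\,w(k)e^{-i\lambda^2t\Sigma(|k|)}+o(1)\;.
\]
Since $|G_\sigma|\le1$, a partition of unity and an approximation argument extend this to all continuous $w$ with compact support in $\{|p|>1\}$. The convergence is uniform on compact families of such functions. We apply it to the family $w\,e^{i\tau\Sigma}$, $0\le\tau\le2T$, and return to the original units. This proves (\ref{eq:main}). \qed

\appendix

\section{Proof of Lemma \ref{lem:contact}}\label{app:contact}

In this appendix the exponents of $R$ do not depend on $b$. Let $\Phi,\Phi'$ be unit vectors in the range of $\Pi_M$. Leaving out the term $-8\pi\lambda\rho_0a(f)$, which is common to $J_0$ and $J^b$, we have to compute
\begin{equation}\label{eq:Jmat}
\sum_{\sigma,\sigma'}\int dx_1dx_2\,V(x_1-x_2)\,\langle f_\sigma(x_1)a_{x_2,\sigma'}\Phi',\,a_{x_2,\sigma'}a_{x_1,\sigma}\Phi\rangle\;.
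\end{equation}
By Lemmas \ref{lem:point} and \ref{lem:tail}, replacing $a_{x_2}\Phi'$ by $\Pi_{\sqrt b}\,a(\delta^{b^{1/4}}_{x_2})\Phi'$ costs $O_R(\lambda^2b^{-1/8})$. We set $x_{1,2}=x\pm y/2$, and expand the left vector to first order in $y$. The remainder contributes $O_R(\lambda^3b^{1/2})$. We are left with terms $\int V\gamma$ and $\int Vy_i\gamma$, where
\[
\gamma(y)=\int dx\,\langle\Xi(x),a_{x-y/2,\sigma'}a_{x+y/2,\sigma}\Phi\rangle\;.
\]
Here $\Xi$ takes values in the range of $\Pi_{\sqrt b}$, and has momenta $O(b^{1/4})$. Its $L^1$ norm is $O_R(1)$ in the zeroth order term, and $O_R(b^{1/4})$ in the first order term.

We use (\ref{eq:pull}) with $n=2$, and move $K$ and $\Delta_x$ onto $\Xi$. This produces functions of the same type as $\gamma$, larger by a factor $O(b^{1/2})$. The terms $V*\varrho$ are bounded by (\ref{eq:point}). For the zeroth order term, we obtain $\gamma_0=\gamma,\gamma_1,\gamma_2,\dots$ such that, pointwise,
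\begin{equation}\label{eq:gam}
(-2\Delta+V)\gamma_j=\gamma_{j+1}+O_R(\lambda b^{(j+1)/2})\;,\qquad\gamma_j=O_R(b^{j/2})\;.
\end{equation}
For the first order term there is an extra factor $b^{1/4}$.

\step{The first order term.} Only the part $\gamma^-$ of $\gamma$ that is odd in $y_i$ contributes. It vanishes on the plane $y_i=0$. As $V\ge0$ is radial, (\ref{eq:gam}) and Kato's inequality give $-\Delta|\gamma^-|\le R^Cb$. The maximum principle in the unit half-ball yields $|\gamma^-(y)|\le R^Cb|y_i|$ near the origin. So this term is $O_R(\lambda^3b)$.

\step{The zeroth order term.} Let $\varphi$ solve the scattering equation $(-2\Delta+V)\varphi=V$ in $\mathbb R^3$, with $\varphi\to0$ at infinity. Then $U=V(1-\varphi)\ge0$ is radial, $\int U=8\pi\lambda$, and $\hat\varphi=\hat U/2q^2$. The functions $\varphi_j=(-2\Delta)^{-j}(\varphi-\delta^b*\varphi)$ decay rapidly, and by scaling
\[
\|\varphi_j\|_1\le C_j\lambda b^{-2j-2}\;,\qquad\|\varphi_j\|_\infty\le C_j\lambda b^{1-2j}\quad\text{for }j\ge1\text{ in the second bound.}
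\]
The scattering equation gives
\begin{equation}\label{eq:scat}
V\,(1-\delta^b*\varphi)=\delta^b*U+(-2\Delta+V)\varphi_0\;.
\end{equation}
We pair the last term with $\gamma$. By (\ref{eq:gam}), for $j\ge1$,
\[
\int\varphi_0(-2\Delta+V)\gamma=\int\varphi_0\gamma_1+O_R(\lambda^2b^{-1/2})\;,\qquad\int\varphi_{j-1}\gamma_j=\int\varphi_j\gamma_{j+1}+O_R(\lambda^2b^{-1/2})\;.
\]
For $j$ large, $\int\varphi_j\gamma_{j+1}$ is negligible. So this pairing is $O_R(\lambda^2b^{-1/2})$.

Next, $\delta^b*U=8\pi\lambda\delta^b+O(\lambda^3b^2)$ in $L^1$. On the support of $V$ we have $\delta^b*\varphi=g_b/(8\pi\lambda)-1+O(\lambda^3b^3)$. Thus (\ref{eq:scat}) implies
\[
\int V\gamma=g_b\int\delta^b\gamma+O_R(\lambda^2b^{-1/2}+\lambda^3b^2)\;.
\]
For $\sigma=\sigma'$ the main term vanishes, because $\gamma$ is odd. For $\sigma\ne\sigma'$, we use Lemma \ref{lem:tail} again to replace $\Xi(x)$ by $f_\sigma(x)a_{\sigma'}(\delta^b_x)\Phi'$. This gives the matrix element of $J^b(f)$. The total error is $O_R(\lambda^2b^{-1/8}+\lambda^3b^2)$, which proves the lemma. \qed

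\section{A Lieb-Robinson bound with the free velocity}

\begin{lemma}\label{lem:LR}
Let $\xi_{\rm s}\in C_c^\infty(\mathbb R^3)$ be real and even, and $\sup|\nabla\xi_{\rm s}|\le v<v'$. Let $\alpha_t$ be the dynamics of $\dG(\xi_{\rm s})+\int dx\,W_x$, where $W_x=O_R(\lambda)$ is even, self-adjoint and local at $x$. Let $A$, $B$ be odd operators of norm one, local at $x$ and at $0$. Then $\{\alpha_t(A),B\}\approx0$ for $|x|\ge v't+R^C$ and $0\le t\le\lambda^{-3}$.
\end{lemma}

\begin{proof}
By the usual Lieb-Robinson bound, we can work in $\mathbb R^3$. Write $\dG(\xi_{\rm s})=\int dx\,q_x$, with $q_x=\frac12(a^*(g^1_x)a(g^2_x)+\text{h.c.})$. Here $\hat g^1=\xi_{\rm s}$, and $\hat g^2\in C_c^\infty$ is real, even and equal to $1$ on $\operatorname{supp}\xi_{\rm s}$. We truncate $g^1,g^2$ smoothly at distance $R$. This has a negligible effect on the dynamics, and makes $\xi_{\rm s}$ entire.

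Let $R_1\ge R^2$ be a moderate bound on the radii of all supports, and let $\mathbf e$ be a unit vector. Then $|\im\xi_{\rm s}(p\pm i\mathbf e/R_1)|\le(v+o(1))/R_1$. Let $k_t$ be the convolution kernel of $e^{it\xi_{\rm s}}$. Bounding the $L^1$ norm of a function by the $H^2$ norm of its Fourier transform, we get
\begin{equation}\label{eq:kt}
\int e^{\mathbf e\cdot x/R_1}|k_t|(dx)\le C(1+t)^3e^{(v+o(1))t/R_1}\;.
\end{equation}

We write $[\cdot,\cdot]$ for the graded commutator. Let $u(x,t)$ be the maximum of $\|[\alpha_t(a^\sharp(g^i_x)),B]\|$ over $i$, $\sharp$ and the spin. Let $U(x,t)$ be the supremum of $\|[\alpha_t(A),B]\|$ over all even or odd $A$ of norm one, supported within $3R_1$ of $x$. In the equation of motion of $[\alpha_t(A),B]$, we use the Jacobi identity and remove the norm preserving term, as in \cite{NSY}. This gives
\[
U(x,t)\le U(x,0)+R^C\int_0^tds\sup_{|y-x|\le4R_1}\big(u(y,s)+\lambda U(y,s)\big)\;.
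\]
Duhamel's formula around the free evolution gives
\[
u(\cdot,t)\le|k_t|*u(\cdot,0)+\lambda R^C\int_0^tds\,|k_{t-s}|*U(\cdot,s)\;.
\]

Let $\bar u$, $\bar U$ be the suprema of $u$, $U$ with the weight $e^{(\mathbf e\cdot x-v't)/R_1}$, for $t\le\lambda^{-3}$. They are finite, by the usual bound. By (\ref{eq:kt}) and $v<v'$, all time integrals are moderate. Hence $\bar U\le R^C(1+\bar u+\lambda\bar U)$ and $\bar u\le R^C(1+\lambda\bar U)$. So $\bar U$ is moderate. We conclude by taking $\mathbf e=x/|x|$ and $|x|\ge v't+RR_1$.
\end{proof}

\section{Properties of the function $\Sigma$}\label{app:Sigma}

Let $k,p,p_\pm$ denote the moduli of the corresponding vectors. Let $\mathfrak l$ be the length of the interval $[|k-p|,k+p]\cap[|p_+-p_-|,p_++p_-]$, which is the range of the modulus of the total momentum. Integrating over the angles, we get
\begin{equation}\label{eq:dos}
(8\pi)^2\int\frac{dpdq}{(2\pi)^6}\,N\,\delta(\Omega-s)=\frac1{2\pi^2k}\int d(p_+^2)\,d(p_-^2)\,N\,\mathfrak l\;,
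\end{equation}
where $p^2=p_+^2+p_-^2-k^2-s\ge0$. The domain is a union of bounded polygons, whose sides depend in a Lipschitz way on $k$ and $s$, and $\mathfrak l$ is H\"older continuous. So (\ref{eq:dos}) is locally bounded and H\"older continuous in $k>0$ and $s$. By the Plemelj-Privalov theorem, $\Sigma(k,i\eta)$ converges locally uniformly as $\eta\downarrow0$.

For $s=0$ and $k>1$, only the region $p<1<p_\pm$ contributes, and there $\mathfrak l=2p$. With $u=p^2$, we find
\[
-\im\Sigma(k)=\frac1{\pi k}\int_{(2-k^2)_+}^1du\,\sqrt u\,(k^2+u-2)\;,
\]
which is (\ref{eq:ImSigma}).

\end{document}
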